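Claude

*Autonomous unpublished manuscript*

# The Ergodicity of Falling Particle Systems

**Abstract.** We prove that a particle falling under constant acceleration in a simplicial cone with pairwise non-acute edges (a wide wedge) is ergodic and K-mixing, in every dimension, unless the cone is an orthogonal product. In particular, any number of particles bouncing on a common moving floor form a K-flow, for all masses. For Wojtkowski's balls falling onto a fixed floor, with arbitrary masses $m_1>m_2\ge\dots\ge m_n$, we prove that singularities of different order never coincide. We also show that ergodic components can be separated only along orbits of triple collisions at which Chernov's transversality condition fails. The ergodicity of that model thus follows from this one condition, which we do not prove.

## 1. Introduction

The falling ball model of M. Wojtkowski [W(1990)-I] belongs to a family of Hamiltonian systems that he studied in [W(1998)]. Let $W$ be the cone spanned by a basis $e_1,\dots,e_n$ ($n\ge2$) of a Euclidean space, and let $\gamma$ be a vector with $\langle\gamma,e_i\rangle>0$ for all $i$. A point moves in $W$ with acceleration $-\gamma$ and is reflected elastically at the boundary. The energy level

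$$H=\tfrac12|v|^2+\langle\gamma,q\rangle=1$$

is a compact phase space $\mathbf M$. The flow $\{\psi^t\}$ is defined almost everywhere on it and preserves the Liouville measure $\mu$. We consider two cases.

**(F) Falling balls.** Here $W=\{0\le q_1\le\dots\le q_n\}$, the inner product is $\sum m_iq_iq_i'$, and $\gamma=(1,\dots,1)$. Unless stated otherwise, $m_1>m_2\ge\dots\ge m_n>0$.

**(W) Wide wedges.** Here $\langle e_i,e_j\rangle\le0$ for $i\ne j$. Unless stated otherwise, the wedge is *irreducible*: its generators do not split into two mutually orthogonal groups.

The central problem of the subject is the following.

**Wojtkowski's Conjecture.** *If $m_1\ge\dots\ge m_n$ and $m_1\neq m_n$, then the falling ball flow is completely hyperbolic and ergodic.*

Complete hyperbolicity was proved in case (F) by Simányi [Sim(1996)], and for wedges with pairwise obtuse generators by Wojtkowski [W(1998)]. The earlier results on ergodicity are these.

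(1) Two falling balls are ergodic, [Ch(1991)], [L-W(1995)].

(2) Hofbauer-Tsiflakos [H-T(2020)-I-II] proved ergodicity for the three-dimensional wide wedges that arise by unfolding three balls with special masses.

(3) In [Sim(2022)] the ergodicity of falling balls is derived, for almost every mass vector, from two assumptions: singularities of different order are transversal to each other, and they are transversal to the invariant manifolds. The preprint [Sim(2024)] asserts both assumptions, and hence ergodicity, for almost every mass vector. Its proof of the second one passes a full-rank property to a $C^1$ limit. We could not justify this step, and we use neither paper.

Our first result settles the question of ergodicity for all wide wedges.

**Theorem 1.** *Let $n\ge2$, $\langle e_i,e_j\rangle\le0$ for $i\ne j$, and $\langle\gamma,e_i\rangle>0$. The flow $(\mathbf M,\{\psi^t\},\mu)$ is ergodic if and only if the wedge is irreducible. In that case it is a K-flow.*

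**Corollary.** *Let $n$ particles at positions $q_i\ge q_0$ bounce elastically on a moving floor at $q_0$, without colliding with each other, with the Hamiltonian*

$$H=\sum_{i=0}^n\frac{p_i^2}{2m_i}+\sum_{i=1}^n a_i(q_i-q_0).$$

*For all $n\ge2$, $m_i>0$ and $a_i>0$, the flow with fixed center of mass and fixed energy is a K-flow.*

Indeed, in the coordinates $q_i-q_0\ge0$ the kinetic energy has the matrix $m_i\delta_{ij}-m_im_j/(m_0+\dots+m_n)$, whose off-diagonal entries are negative.

For the fixed floor we first show that singularities never coincide, with no exceptional set of masses. By a *multiple collision* we mean a collision of three balls, or of two balls with the floor.

**Theorem 2.** *Let $m_1\ge\dots\ge m_n>0$. Almost every orbit issuing from a multiple collision, with respect to the hypersurface measure, never has another one.*

The orbits issuing from triple collisions fill a hypersurface. We shall see that a stable subspace is defined along each of them that has no further multiple collision. Call such an orbit *trapped* if this subspace is tangent to the hypersurface; an explicit test is given in Lemma 3.2. Chernov's transversality condition (condition 5' of [Ch(1993)]) then reads:

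**(T)** *The trapped orbits have zero hypersurface measure.*

**Theorem 3.** *Let $m_1>m_2\ge\dots\ge m_n>0$. There is an open set of full measure in which every invariant set has locally finite perimeter. Up to a set of zero hypersurface measure, the reduced boundary of an invariant set lies on trapped orbits and their time reversals. If (T) holds, then the falling ball flow is a K-flow, and in particular it is ergodic.*

We do not prove (T), so Wojtkowski's conjecture for the fixed floor is not settled here. Theorem 3 shows that, for every mass vector of case (F), nothing else is missing.

The proofs use three new ingredients. The first is a norm whose square is convex along every linearized orbit. It replaces the non-contraction hypothesis of [L-W(1995)], which was known only conditionally for general $n$, [H-T(2020)-II]. The second is a maximum principle argument for complexified orbits, which gives Theorem 2. The third is the use of sets of finite perimeter in place of the local ergodicity theorem.

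**Remark.** By [Ch-H(1996)] or [O-W(1998)], the K-flows above are Bernoulli.

## 2. Prerequisites

Put $d=n-1$. Constants $c,C>0$ may change from line to line. Statements about the future have counterparts for the past, obtained by the reversal $v\mapsto-v$.

*Corners and regular orbits*

The inner normals of the facets of $W$ form the dual basis $e_1^*,\dots,e_n^*$. A *corner* is the intersection of two non-orthogonal facets. In case (F) the corners are the *floor corner* $q_1=q_2=0$ and the *triple corners* $q_k=q_{k+1}=q_{k+2}$.

In case (W) the Gram matrix $G=(\langle e_i,e_j\rangle)$ is positive definite with nonpositive off-diagonal entries. Hence the inverse of each principal submatrix has nonnegative entries, and by irreducibility all entries of $G^{-1}=(\langle e_i^*,e_j^*\rangle)$ are positive, see Chapter 6 of [B-P(1994)]. So every face of codimension two is a corner, and we call all of them floor corners.

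In both cases $\gamma\in W$, so the distance to a facet is a concave function of time during a flight. An orbit coming from the interior therefore meets the facets transversally. We call such an orbit segment *regular* if it meets no corner. Its simultaneous collisions, if any, commute, and its collisions do not accumulate (see the Appendix). The flow is analytic near a regular segment with interior endpoints.

*Chambers*

We use the subdivision of a wide wedge from [W(1998)]. For $I\subset\{1,\dots,n\}$ let $\gamma_I$ be the orthogonal projection of $\gamma$ to $E_I=\operatorname{span}\{e_i:i\in I\}$. By the above, its coordinates in the basis $(e_i)_{i\in I}$ are positive. For an ordering $(i_1,\dots,i_n)$ of the indices put

$$I_k=\{i_k,\dots,i_n\},\qquad f_k=\gamma_{I_k}-\gamma_{I_{k+1}},\qquad m_k=|f_k|^2 .$$

The cone spanned by $\gamma_{I_1},\dots,\gamma_{I_n}$ is called a *chamber*. The $n!$ chambers form a barycentric subdivision of $W$. The vectors $f_k$ are mutually orthogonal, and $f_k$ is a positive multiple of the vector dual to $e_{i_k}$ in $E_{I_k}$. In the coordinates $q=\sum q_kf_k$, the chamber, the inner product and $\gamma$ are

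(2.1) $$0\le q_1\le\dots\le q_n,\qquad \sum m_kq_kq_k',\qquad \gamma=(1,\dots,1).$$

The *floor* $q_1=0$ lies in the facet with normal $e_{i_1}^*$. The *wall* $q_k=q_{k+1}$ is shared with the chamber in which $i_k$ and $i_{k+1}$ are interchanged.

In case (F) the cone $W$ is itself a chamber. At a collision of two balls we reflect the chamber instead of the orbit; this *unfolding* fixes $\gamma$. Thus in both cases the orbit passes freely through walls and is reflected at floors. Let $\mathbf M^\circ$ be the set of phase points lying over the interior of a chamber. To each chamber we attach the trilinear form

$$B(x,y,z)=\sum m_kx_ky_kz_k .$$

**Lemma 2.2.** *Let $\nu$ be the unit normal of the wall $q_k=q_{k+1}$ pointing into the adjacent chamber, whose data we mark by primes. Then*

$$B'(x,y,z)-B(x,y,z)=\kappa\langle\nu,x\rangle\langle\nu,y\rangle\langle\nu,z\rangle,\qquad\kappa\ge0 .$$

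*If $\kappa=0$, then $f_k'=f_{k+1}$ and $f_{k+1}'=f_k$. In case (W), $\kappa>0$ for $k=1$. In case (F), $\kappa>0$ if and only if $m_k>m_{k+1}$.*

**Proof.** The two frames differ only in the plane of $f_k,f_{k+1}$, and $f:=f_k+f_{k+1}=f_k'+f_{k+1}'$. The vectors $f_k$ and $f_k'$ lie on opposite sides of $f$, at angles $\beta,\beta'\in(0,\pi/2)$. For $x=Vf+u\nu$ we have $x_k=V+u\tan\beta/|f|$ and $x_{k+1}=V-u\cot\beta/|f|$, whence

$$m_kx_k^3+m_{k+1}x_{k+1}^3=|f|^2V^3+3Vu^2-\frac{2\cot2\beta}{|f|}\,u^3 .$$

In the other frame $(u,\beta)$ is replaced by $(-u,\beta')$. So $\kappa=2(\cot2\beta+\cot2\beta')/|f|$. This has the sign of $\cos(\beta+\beta')$, that is, of $\langle f_k,f_k'\rangle$.

In case (W), $\langle f_k,f_k'\rangle$ is a positive multiple of an entry of the inverse Gram matrix of $(e_i)_{i\in I_k}$. In case (F), $\beta=\beta'$ and $\cos^2\beta=m_k/(m_k+m_{k+1})$. All assertions follow. $\square$

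*A convex norm*

For a tangent vector $w=(\delta q,\delta v)$ at $(q,v)$ write $w_t=D\psi^tw$, and put

(2.3) $$Q(w)=\langle\delta q,\delta v\rangle+B(v,\delta v,\delta v),\qquad N(w)=\tfrac12|\delta q|^2+B(q,\delta v,\delta v).$$

With $\delta h_k=m_k(\delta q_k+v_k\delta v_k)$ we have $Q=\sum\delta h_k\delta v_k$, which is Wojtkowski's form. The form $N$ is nonnegative by (2.1), and it is positive definite over the interior of $W$. By Lemma 2.2 it is continuous across the walls.

**Lemma 2.4.** *Along a regular orbit $Q(w_t)$ is nondecreasing, and $N(w_t)$ is a convex function of $t$ with derivative $Q(w_t)$.*

**Proof.** During a flight $\delta\dot q=\delta v$, $\delta\dot v=0$ and $\dot v=-\gamma$. Since $B(\gamma,\cdot,\cdot)$ is the inner product, $\dot Q=0$ and $\dot N=Q$. At a wall $N$ does not jump, while $Q$ jumps by

(2.5) $$\kappa\langle\nu,v\rangle\langle\nu,\delta v\rangle^2\ge0 .$$

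At a floor collision with $v_1^+=r>0$ we have $\delta q_1^+=-\delta q_1^-$ and

(2.6) $$\delta h_1^+=\delta h_1^-,\qquad \delta v_1^+=\delta v_1^-+\frac{2\delta h_1}{m_1r},\qquad Q^+-Q^-=\frac{2\delta h_1^2}{m_1r}\ge0 .$$

As $q_1=0$, again $N$ does not jump. If several events are simultaneous, we order them as they occur on a sequence of nearby generic orbits and pass to the limit. $\square$

In case (F) only $m_1\ge\dots\ge m_n$ was needed here.

*Factorization with respect to the flow direction*

Let $X=(v,-\gamma)$ be the vector field of the flow, and let $\omega=\langle dq\wedge dv\rangle$. The homogeneity of the system provides the contact form

(2.7) $$\alpha=\langle v,dq\rangle-2\langle q,dv\rangle,\qquad\alpha(X)=2H,\qquad d\alpha=-3\omega .$$

The number $\alpha(w_t)$ does not jump at collisions, and its derivative during a flight is $-dH(w)$. So $\mathcal T_x=\ker\alpha\cap T_x\mathbf M$ is an invariant symplectic complement of $X$. On $T_x\mathbf M$ the form $Q$ is unchanged by adding multiples of $X$. On $\mathcal T_x$ it has signature $(d,d)$.

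*Sufficiency*

**Definition 2.8.** *A regular segment $\psi^{[t_-,t_+]}x$ with endpoints in $\mathbf M^\circ$ is **sufficient** if $Q(w_{t_+})>Q(w_{t_-})$ for all nonzero $w\in\mathcal T_x$.*

This is an open condition. Call an orbit *tangential* if at some moment it lies on a wall with velocity tangent to that wall. Regular orbits can be tangential only in case (W). The set $\langle\nu,q\rangle=\langle\nu,v\rangle=0$ is preserved by free flight, so these orbits lie in countably many submanifolds of codimension two.

**Lemma 2.9.** *There is a countable union $\mathcal H$ of linear hyperplanes with the following property. If $x=(q,v)\in\mathbf M^\circ$ has a regular, non-tangential future and $v\notin\mathcal H$, then some segment $\psi^{[0,t]}x$ is sufficient.*

**Proof.** In case (F) this is contained in Section 3 of [Sim(1996)]. We adapt that argument to cover both cases. The vectors for which $Q$ is constant on $[0,t]$ form a subspace that decreases with $t$. So it is enough to show that a vector $w\in T_x\mathbf M$ with constant $Q(w_t)$, $t\ge0$, is a multiple of $X$.

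By (2.6), $\delta v$ is a constant vector in the unfolded space. At a wall with $\kappa>0$, (2.5) gives $\delta v_k=\delta v_{k+1}=\delta v_k'=\delta v_{k+1}'$. At a wall with $\kappa=0$ these two coordinates are interchanged. So if we label the coordinates, and interchange the labels in places $k$ and $k+1$ at each crossing, then every label carries a constant value.

In case (W) take $i_k$ as the label in place $k$. The number $\langle v,e_i\rangle$ decreases at a constant rate except at collisions with the $i$-th facet. Hence every facet is hit, and every label reaches the first place. The label in the first place changes only at walls with $\kappa>0$. So all values are equal.

In case (F) we need not interchange the labels when $\kappa>0$. Then each label stays in its block of equal masses and moves as a particle passing freely through the others of that block. Unless it is the first ball, it must collide with the block below. By induction all values equal $\delta v_1$.

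Thus $\delta v$ is parallel to $\gamma$, and after subtracting a multiple of $X$ we have $\delta v=0$. Now $\delta q=\zeta$ is a constant vector, orthogonal to $\gamma$ and, by (2.6), to the normals of all floors that are hit. In case (W) this gives $\zeta=0$. In case (F) the function $\langle\zeta,q(t)\rangle$ is linear and bounded, so $\langle\zeta,v\rangle=0$. The space of all such $\zeta$ is determined by a finite collision sequence. Pick one nonzero vector in each nonzero space of this kind, and let $\mathcal H$ be the union of their orthogonal complements. $\square$

*Stable and unstable leaves*

By Lemma 2.9 and Theorem 5.1 of [W(1985)], the collision map has nonzero characteristic exponents almost everywhere. This map is semialgebraic, so the Łojasiewicz inequality gives the power bounds near the singularities required in [K-S(1986)]. We use two standard consequences of that theory, see also [L-W(1995)].

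(P1) Almost every point has a local unstable manifold. Its points have regular pasts, and its tangent vectors contract exponentially in the past. The *unstable leaf* of $x$ is the union of the regular orbits through the local unstable manifolds of the points of the orbit of $x$. It is an immersed manifold of dimension $d+1$. Stable leaves are defined symmetrically.

(P2) Let $\Omega$ be an invariant set of full measure, and let $D$ be a disc transversal to the flow. For almost every $(y,y')\in D\times D$, the transversal intersection points in $D$ of the stable leaf of $y$ and the unstable leaf of $y'$ belong to $\Omega$. By Hopf's argument, a given invariant function has equal values at $y$ and $y'$ for almost every pair that has such an intersection point.

For *every* $x\in\mathbf M^\circ$ with a regular future we define

(2.10) $$E^s(x)=\Big\{w\in\mathcal T_x:\ \sup_{t\ge0}N(w_t)<\infty\Big\}.$$

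The space $E^u(x)$ is defined in the same way from the past.

**Lemma 2.11.** *$E^s(x)$ is a Lagrangian subspace of $\mathcal T_x$, and it is continuous on the set where it is defined. The stable leaves are tangent to $E^s\oplus\mathbb RX$.*

**Proof.** The set $E^s(x)$ is a subspace because $N\ge0$. By convexity it consists of the vectors with nonincreasing $N(w_t)$. Hence $Q\le0$ on it, and $\dim E^s(x)\le d$. Together with (P1) this proves the last assertion, and it shows that $E^s$ is Lagrangian at a dense set of points.

Since the monotonicity of $N(w_t)$ is a closed condition, any limit of spaces $E^s(y)$, $y\to x$, is contained in $E^s(x)$. The bound on the dimension now gives the first two assertions. $\square$

## 3. Singularities Do Not Coincide

### (Proof of Theorem 2)

For a corner let $\Pi$ be its normal plane. Write $v=v_\parallel+v_\perp$ with $v_\perp\in\Pi$, and let $J$ be the rotation of $\Pi$ by a right angle. Let $\mathcal S$ be the manifold of the phase points that lie over the relative interior of a corner and have velocity pointing into the interior of $W$. Denote its Lebesgue measure by $\sigma$.

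The orbits issuing from $\mathcal S$ fill an immersed hypersurface $\Sigma\subset\mathbf M$. Orbits issuing from faces of higher codimension fill a set of codimension at least two. At a point of $\mathcal S$ the tangent space of $\Sigma$ is given by $\langle Jv_\perp,\delta q\rangle=0$. It is the $\omega$-orthogonal complement in $T\mathbf M$ of the vector

(3.1) $$\xi=(0,Jv_\perp)\in\mathcal T .$$

**Lemma 3.2.** *An orbit issuing from $\mathcal S$ with a regular future has $E^s\subset T\Sigma$ if and only if $Q(\xi_t)\le0$ for all $t>0$. This never happens for a floor corner.*

**Proof.** As $E^s$ is Lagrangian, the inclusion means that $\xi_t\in E^s$. This proves the first assertion. At a point of a floor corner, $\Pi$ is orthogonal to every $f_k$ with $q_k>0$. Hence

(3.3) $$N(\xi)=0\quad\text{at a floor corner.}$$

Then $N(\xi_t)$ is convex, zero at $t=0$, and positive for small $t>0$. So it is unbounded. $\square$

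At a collision of the balls $k,k+1,k+2$, the vector $\xi$ changes their momenta in the proportion $(v_{k+1}-v_{k+2}):(v_{k+2}-v_k):(v_k-v_{k+1})$.

Theorem 2 is part of the next statement.

**Proposition 3.4.** *In case (W), and for falling balls with $m_1\ge\dots\ge m_n$, $\sigma$-almost every point of $\mathcal S$ has a regular future.*

**Proof.** Suppose not. Then a set of positive measure of orbits leaves one corner, follows one sequence of collisions, and arrives at one corner. We use the scaling $(q,v,t)\mapsto(\lambda^2q,\lambda v,\lambda t)$ to free the energy, and we allow any departure time.

Describe each parabola of the unfolded orbit by its extrapolated state $x=(q,v)$ at time zero. A reflection at a floor with unit normal $e$ is given by

(3.5) $$r^2=\langle e,v\rangle^2+2\langle e,\gamma\rangle\langle e,q\rangle,\qquad v^+=v+2re,\qquad q^+=q-\frac{2r(\langle e,v\rangle+r)}{\langle e,\gamma\rangle}\,e .$$

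Let $T:x\mapsto x'$ be the composition of these maps along our sequence. It is analytic and symplectic, and it commutes with the scaling.

A parabola through the first corner is determined by the time $t$ of passage, the position $a\in\Pi^\perp$, and the velocity $u+p$ at that time, where $u\in\Pi^\perp$ and $0\ne p\in\Pi$:

$$v=u+p+t\gamma,\qquad q=a-t(u+p)-\tfrac12t^2\gamma .$$

Put $E=\frac12\langle p,p\rangle$ and $b=(t,a,u,E)$. The restriction of $\omega$ to this hypersurface of $\mathbb R^{2n}$ has a one-dimensional kernel. It is spanned by $\xi$, which rotates $p$ and keeps $b$ fixed. We use primes for the last corner.

By analyticity, near a density point of our set $T$ maps the first hypersurface into the second. It therefore maps $\xi$ to a multiple of $\xi'$, and $b$ and $b'$ are functions of each other.

If both corners are floor corners, then by (3.3) the convex function $N(\xi_t)$ vanishes at both ends of the orbit. It is then identically zero, which is absurd. This finishes case (W). In the remaining case we may assume, after reversing time, that the first corner is a triple corner. Then $\gamma\perp\Pi$, so that

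(3.6) $$v_\perp=p,\qquad q_\perp=-tp,$$

while $q_\parallel$ and $v_\parallel$ are functions of $b$.

We now complexify, extending the inner product bilinearly. Let $Z$ be the Zariski closure of the local set of tuples formed by the parameters at both corners and the numbers $r$ of all the reflections. It is irreducible, and it projects dominantly, with generically finite fibers, to the parameter space of either corner. Identities valid on the real piece hold on $Z$.

Let $|\cdot|$ denote the Hermitian norm, and put

$$\|x\|=|q|^{1/2}+|v|,\qquad\|b\|=|t|+|a|^{1/2}+|u|+|E|^{1/2}.$$

The expression for $r^2$ in (3.5) has the same value at $(q^+,v^+)$ as at $(q,v)$. Hence

(3.7) $$c\|x\|\le\|x'\|\le C\|x\|\quad\text{on }Z .$$

**Sublemma 3.8.** *$|t|\le C\|b'\|$ on $Z$.*

**Proof.** By homogeneity and continuity we may take a generic $b'$ with $\|b'\|=1$. Choose isotropic vectors $j_\pm$ in the complexification of $\Pi'$ with $\langle j_+,j_-\rangle=1$. The possible values of $p'$ are

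$$p'=zj_++(E'/z)j_-,\qquad z\ne0 .$$

Take the compact Riemann surface of a component of the curve in $Z$ that lies over $b'$. It covers the $z$-sphere. On it $b$ is constant, and hence so are $t$, $q_\parallel$ and $v_\parallel$.

For $|z|\ge1$, (3.7) gives $|p|\le\|x\|\le C|z|$. So $p/z$ is holomorphic over $1\le|z|\le\infty$. As $z\to\infty$, (3.6) gives $q=O(z)$, hence $\|x\|=|p|+O(|z|^{1/2})$. By (3.7) it follows that $|p/z|\ge c$ at the points over $\infty$, with $c$ independent of $b'$.

By the maximum principle there is a point over $|z|=1$ at which $|p|\ge c$. There $|t||p|=|q_\perp|\le C$. Since $t$ is constant, the sublemma follows. $\square$

Suppose that the last corner is a floor corner, and let $e$ be the normal of that floor. Then

$$\langle e,q'\rangle+t'\langle e,v'\rangle-\tfrac12t'^2\langle e,\gamma\rangle=0,\qquad\langle e,\gamma\rangle>0 .$$

So $|t'|\le C\|x'\|$, and $\|b'\|\le C\|x'\|$. The sublemma gives $|t|\le C\|x\|$. This is impossible, because by (3.6) we can let $p\to0$ and $t\to\infty$ with $x$ bounded.

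So both corners are triple corners. We have $\|b'\|\le C(|t'|+\|x'\|)$ and $|t'||p'|=|q_\perp'|$. Multiplying the inequality of the sublemma by $|p'|$, we obtain

$$|t|\,|p'|\le C\|x\|^2\le C\big(|t||p|+|q_\parallel|+|v|^2\big).$$

Use $(t,p,q_\parallel,v_\parallel)$ as coordinates at the first corner, and fix generic values of the last three. All branches of the algebraic function $t\mapsto p'$ are bounded on bounded sets by (3.7), and they satisfy $\limsup_{t\to\infty}|p'|\le C|p|$. They are therefore constant, and $|p'|\le C|p|$. Thus for fixed $p$ the vector $p'$ is a bounded algebraic function of all the other coordinates. Hence *$p'$ depends on $p$ alone.*

Now $E'$ is a function of $p$ that is invariant under rotation and homogeneous of degree two. So $E'=\lambda E$ with a constant $\lambda>0$.

Return to the real orbits. The vector $\eta=(p,0)$ is tangent to the first hypersurface and keeps $p$ fixed, and $\omega(\eta,\cdot)=dE$. The same holds for $\eta'=(p',0)$. Therefore $DT\eta-\eta'/\lambda$ is a multiple of $\xi'$. Neither $DT\eta$ nor $\eta'$ changes $p'$, so this multiple is zero:

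$$DT(p,0)=(p'/\lambda,0).$$

The form $Q$ vanishes on both of these vectors, so it is constant in between. By (2.6), applied to one reflection after another, the vector remains equal to $(p,0)$, and $p$ is orthogonal to all the floor normals in our sequence.

The possible values of $p$ span $\Pi$. Hence these normals are orthogonal to $\Pi$, and $\Pi'=\Pi$. The $\Pi$-component of the unfolded orbit at time $s$ is then $(s-t)p$ throughout. It cannot vanish again at $s=t'>t$. This contradiction proves Proposition 3.4 and Theorem 2. $\square$

Together with Lemma 2.9 this gives

**Corollary 3.9.** *In cases (F) and (W), $\sigma$-almost every orbit issuing from $\mathcal S$ is regular and contains a sufficient segment.*

## 4. The Boundary of an Invariant Set

Let $x_0\in\mathbf M^\circ$ lie on a sufficient segment $\psi^{[t_-,t_+]}x_0$, where $t_-\le0\le t_+$. Choose a compact neighborhood $V\subset\mathbf M^\circ$ of $x_0$ such that these segments are sufficient for all $y\in V$. Then

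(4.1) $$Q(w_{t_+})-Q(w_{t_-})\ge c|w|^2\qquad(y\in V,\ w\in\mathcal T_y).$$

Let $D'\Subset D\Subset\operatorname{int}V$ be small open $2d$-dimensional discs through $x_0$, transversal to the flow. We identify their tangent spaces with $\mathcal T$ by projecting along $X$. Let $\chi$ be the indicator function of an invariant set, regarded as a function on $D$.

**Main Lemma 4.2.** *The function $\chi$ has locally bounded variation in $D'$. At $|\nabla\chi|$-almost every point $x$ with a regular future, the normal $\mathbf n(x)=d\nabla\chi/d|\nabla\chi|$ annihilates $E^s(x)$. The same holds for the past and $E^u(x)$.*

We begin with the size of the leaves. By (4.1), the form $Q(w_{t_+})+Q(w_{t_-})$ has signature $(d,d)$. It is at least $c|w|^2$ on $E^u$ and at most $-c|w|^2$ on $E^s$. Choose coordinates $(y^u,y^s)\in\mathbb R^d\times\mathbb R^d$ on $D$ in which it equals $|\delta y^u|^2-|\delta y^s|^2$ at $x_0$.

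If $D$ is small, the traces of the unstable leaves on $D$ are locally graphs over $y^u$, and those of the stable leaves are locally graphs over $y^s$. Their slopes are bounded by a constant less than one. Let $r^u(y)$ be the supremum of the radii $r$ such that the unstable leaf of $y$ contains a graph through $y$ over the ball of radius $r$ about $y^u$. Define $r^s$ similarly.

For a curve let $\ell$ denote its length in the metric $\sqrt{2N}$. It bounds the length of the projection of the curve to $W$, and in $V$ it is comparable to the ordinary length.

**Sublemma 4.3.** *There is a $\theta<1$ with the following property. Let $\Gamma$ be a sufficiently short curve in an unstable leaf, tangent to $E^u$ and starting at $y\in D'$. If the orbit of $y$ visits $D'$ at least $j$ times during $(-t,0)$, then $\ell(\psi^{-t}\Gamma)\le C\theta^j\ell(\Gamma)$.*

**Proof.** On $E^u$ we have $Q\ge0$, so $\ell(\psi^{-t}\Gamma)$ is nonincreasing in $t$. Hence the whole curve lies in $V$ at every visit. There (4.1) gives, for its tangent vectors,

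$$Q(w_{t_+})\ge(1+c)Q(w_{t_-}),\qquad c|w|^2\le Q(w_{t_+})\le C|w|^2 .$$

The times between visits are bounded below, so a fixed proportion of the visits can be chosen more than $t_+-t_-$ apart. The monotonicity of $Q$ now gives the estimate. $\square$

Let $U_\varepsilon$ be the set of phase points with $|q_\perp|\le\varepsilon$ for some corner.

**Sublemma 4.4.** *Let $\delta$ be small. For almost every $y\in D'$ with $r^u(y)<\delta$ there are a curve $\Gamma$ as above, with $\ell(\Gamma)\le C\delta$, and a time $t_0>0$ such that*

$$\psi^{-t_0}y\in U_\varepsilon\qquad\text{for }\ \varepsilon=\inf_{t<t_0}\ell(\psi^{-t}\Gamma).$$

**Proof.** Lift the radii of the $\delta$-ball about $y^u$ to the trace of the unstable leaf. One of them cannot be lifted completely. Its maximal lift is a half-open curve of length at most $C\delta$. By sliding its points along the flow for times $O(\delta)$ we make it tangent to $\ker\alpha$. Call the result $\Gamma$, and let $z$ be its limiting endpoint.

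By recurrence, the past orbit of $y$ returns to $D'$ infinitely often at points where the size of the local unstable manifold is bounded below. By Sublemma 4.3, at a sufficiently remote such return the image of $\Gamma$ lies in a compact part of the local leaf. If the past of $z$ were regular, then the image of $z$ would lie there too, and the lift could be continued.

So the past orbit of $z$ meets a corner, for the first time at some moment $-t_0$. For $t<t_0$ the configurations of $\psi^{-t}y$ and $\psi^{-t}z$ are at most $\ell(\psi^{-t}\Gamma)$ apart. Let $t\uparrow t_0$. $\square$

Let $\mathcal O$ be the open set of the initial points of sufficient segments.

**Sublemma 4.5.** *The flux of $\mu$ out of $U_\varepsilon$ is at most $C\varepsilon$. For every $\eta>0$ there are a compact set $\mathcal K\subset\mathcal O$ and a time $T_0$ such that, for small $\varepsilon$, the exiting orbits that miss $\mathcal K$ during the following time $T_0$ carry flux at most $\eta\varepsilon$.*

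**Proof.** Parametrize the exit points near one corner by $q_\parallel$, $q_\perp/\varepsilon$ and $v/|v|$. The parameters range over a bounded set, and the flux is $\varepsilon$ times a bounded density. This proves the first assertion.

Fix generic parameters and let $\varepsilon\to0$. For times of order $\varepsilon$, the rescaled normal motion converges to a straight billiard trajectory in a planar sector. After finitely many reflections this trajectory escapes in an interior direction $Rv_\perp$, where $R$ belongs to a finite set of isometries. So the orbit converges to the orbit issuing from $(q_\parallel,v_\parallel+Rv_\perp)\in\mathcal S$, as long as the latter is regular.

By Corollary 3.9, for almost all parameters the limiting orbit enters $\mathcal O$. Exhaust $\mathcal O$ by relatively compact open sets and apply dominated convergence. $\square$

The next lemma plays the role of the tail bound of [S-Ch(1987)], [K-S-Sz(1990)] and [L-W(1995)], and it follows their scheme of counting returns.

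**Lemma 4.6.** *Let $\rho^u_\delta$ be $\delta^{-1}$ times the Lebesgue measure on $\{y\in D':r^u(y)<\delta\}$. These measures have bounded mass as $\delta\to0$. Each of their weak limits on $D'$ vanishes on the set of points with a regular past. The symmetric statement holds for the measures $\rho^s_\delta$.*

**Proof.** For $y$ as in Sublemma 4.4, let $j$ be the number of visits to $D'$ during $(-t_0,0)$. Then $\psi^{-t_0}y\in U_\varepsilon$ with $\varepsilon=C\theta^j\delta$. Since $U_\varepsilon$ misses $D$, the point $y$ is the $(j+1)$-st visit to $D'$ after an exit from $U_\varepsilon$. The flow preserves flux, so the points with a given $j$ have measure at most $C\theta^j\delta$. Summing over $j$ proves the first assertion.

Given $\eta_0>0$, choose $j_0$ so that the terms with $j\ge j_0$ contribute at most $\eta_0\delta$. Apply Sublemma 4.5 with $\eta=\eta_0/j_0$. Let $T$ be large, let $O_T\subset D'$ be the open set of points whose orbits are regular on $[-T,0]$, and let $Y\subset O_T$ be compact.

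For small $\delta$ and $y\in Y$, the exit occurs before time $-T$. Among such points with $j<j_0$, all but a set of measure $C\eta_0\delta$ have $\psi^{-s}y\in\mathcal K$ for some $s$ with $T-T_0\le s<t_0$. The curve $\psi^{-s}\Gamma$ then lies in a fixed compact subset of $\mathcal O$. So there are constants $c_1,T_1$, depending only on $\mathcal K$, such that the tangent vectors $w$ of $\Gamma$ satisfy

$$Q(w_{-s+t})\ge c_1N(w_{-s})\qquad(T_1\le t\le s).$$

Since $\dot N=Q\ge0$, we get $N(w)\ge c_1(s-T_1)N(w_{-s})$. Thus $\psi^{-t_0}y$ even lies in $U_{\varepsilon'}$ with $\varepsilon'=C_1\delta/\sqrt T$, where $C_1$ does not depend on $T$. By the flux bound these points have measure at most $Cj_0\varepsilon'$, which is less than $\eta_0\delta$ for large $T$.

So every weak limit gives $O_T$ mass at most $C\eta_0$. This set contains all points with a regular past, and $\eta_0$ was arbitrary. $\square$

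*Finishing the Proof of Main Lemma 4.2*

The bound on the slopes gives a constant $K$ with the following property. If a stable graph and an unstable graph have radius $K\delta$, and their centers are at most $2\delta$ apart, then they intersect transversally. By (P2) and Lemma 4.6, for every compact $Y\subset D'$,

$$\int_{|z|\le1}\int_Y|\chi(y+\delta z)-\chi(y)|\,dy\,dz\le C\delta .$$

The mollifications of $\chi$ at scale $\delta$ therefore have gradients bounded in $L^1(Y)$. This proves that $\chi$ has locally bounded variation.

Choose one sequence $\delta\to0$ along which $\rho^u_{K\delta}\to\rho^u$ and $\rho^s_{(L+K)\delta}\to\rho^s_L$ for every integer $L\ge1$. Let $x\in D'$ have a regular future, let $e\in E^s(x)$ be a unit vector, and fix $L$. By Lemma 2.11, every stable space near $x$ contains a vector that has the same $y^s$-component as $e$ and is within $1/L$ of $e$.

Let $y$ be near $x$, with $r^s(y)\ge(L+K)\delta$. Its stable graph passes within $\delta$ of $y+L\delta e$ and extends $K\delta$ beyond that point. So it meets the unstable graph of every $y'$ with $|y'-y-L\delta e|\le\delta$ and $r^u(y')\ge K\delta$. For almost all such pairs, $\chi(y)=\chi(y')$.

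Let $\mathcal B$ be a small open ball about $x$, and let $\varphi\in C^1_c(\mathcal B)$ with $|\varphi|\le1$. As $\delta\to0$, the expression

$$\frac1{L\delta}\int_{|z|\le1}\int\big[\chi(y+L\delta e+\delta z)-\chi(y)\big]\varphi(y)\,dy\,dz$$

tends to a fixed nonzero multiple of $\int\chi\,\partial_e\varphi$, because $z$ has mean zero. The bracket can be nonzero only when one of the two leaves is too short. Hence

(4.7) $$|\partial_e\chi|(\mathcal B)\le C\rho_L^s(\mathcal B)+\frac CL\,\rho^u(\mathcal B),$$

where $C$ does not depend on $L$.

Divide (4.7) by $|\nabla\chi|(\mathcal B)$ and shrink $\mathcal B$. We apply the Besicovitch differentiation theorem (Theorem 2.22 of [A-F-P(2000)]). At $|\nabla\chi|$-almost every $x$ the density of $\rho^u$ with respect to $|\nabla\chi|$ is finite. By Lemma 4.6, the densities of all the $\rho_L^s$ vanish at almost every $x$ with a regular future. At such points $|\langle\mathbf n(x),e\rangle|\le C(x)/L$ for every $L$. So $\langle\mathbf n(x),e\rangle=0$, and Main Lemma 4.2 is proved. $\square$

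## 5. Ergodicity and the K-Property

### (Proof of Theorems 1 and 3)

Let $\mathcal G$ be the set of phase points over the interior of $W$ that lie on a sufficient segment. It is open, and it has full measure by Lemma 2.9. Let $A$ be an invariant set with indicator function $\chi$.

*The location of the boundary*

By Main Lemma 4.2 and invariance, $A$ has locally finite perimeter in $\mathcal G$. By De Giorgi's theorem (Theorem 3.59 of [A-F-P(2000)]), $|\nabla\chi|$ is the hypersurface measure on the reduced boundary $\partial^*A$, which is rectifiable.

In the discs of Section 4, the spaces $E^s$ and $E^u$ are complementary wherever both are defined, so a unit normal cannot annihilate both. Therefore almost every point of $\partial^*A$ lies on $\Sigma$ or on its time reversal.

At almost every point of $\partial^*A\cap\Sigma$ these two sets have the same tangent space. By Proposition 3.4, almost every such point has a regular future. The Main Lemma then gives $E^s\subset T\Sigma$. By Lemma 3.2 the orbit issues from a triple corner and is trapped. This proves the assertions of Theorem 3 about the perimeter and the reduced boundary.

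*Ergodicity*

Assume now that we are in case (W), where there are no triple corners, or in case (F) with (T). Then $\nabla\chi=0$ in $\mathcal G$, so we may take $\chi$ to be locally constant there.

By Lemma 2.9, applied in both time directions, an interior point outside $\mathcal G$ has $v\in\mathcal H$, or a tangential orbit, or an orbit that meets corners both in the past and in the future. The points of the last two kinds form a set of zero $(2n-2)$-dimensional Hausdorff measure, by Proposition 3.4.

For $|v|^2<2$, the interior phase points with velocity $v$ form an open simplex of dimension $n-1$. By the coarea inequality, for almost every $v$ the complement of $\mathcal G$ meets this simplex in a closed set of zero $(n-2)$-dimensional measure. Such a set does not disconnect the simplex. Hence $\chi(q,v)=F(v)$ almost everywhere.

Invariance under free flight gives $\partial_\gamma F=0$. Invariance across a collision then gives $F\circ R=F$ for the reflection $R$ in any facet. So the space of the directions $u$ with $\partial_uF=0$ is nonzero and invariant under all these reflections. Such a space contains every facet normal to which it is not orthogonal. In both cases the non-orthogonality graph of the normals is connected, so the space contains all of them. Thus $F$ is constant, and the flow is ergodic.

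A reducible wedge is an orthogonal product, and the energy of one factor is a nonconstant first integral. This gives the converse in Theorem 1.

*The K-property*

We use the classical quadrilateral argument for contact flows, see [K-B(1994)]. Take refining finite partitions of $\mathbf M$ with piecewise smooth boundaries and diameters tending to zero. The Pinsker $\sigma$-algebra of $\psi^1$ is generated by their future tails, and also by their past tails, [R-S(1961)].

By the Borel–Cantelli lemma, for almost every $x$ and all large $k$ the point $\psi^kx$ is at distance at least $k^{-2}$ from the boundaries of a given partition, including $\partial\mathbf M$. Near such a point $N(w)\ge ck^{-2}|w|^2$. By Sublemma 4.3 and the ergodic theorem, short curves through $x$ tangent to $E^s$ shrink exponentially in the length $\ell$. Their points therefore eventually have the same names as $x$. So, outside a null set, a Pinsker-measurable function has equal values at the two ends of such a curve. The same holds for $E^u$.

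Let $g$ be bounded and Pinsker-measurable. After convolution along the flow we may assume that $g$ is continuous along orbits. Let $y\in D'$ be a typical density point of a set $\{r^s,r^u>r_0\}$, and let $y'$ be a nearby point of this set. The four graphs through $y$ and $y'$ contain a closed quadrilateral.

Lift it along the flow to a path tangent to $\ker\alpha$. The lift leads from $y$ to $\psi^\tau y$. By (P2), for almost every $y'$,

$$g(\psi^{t+\tau}y)=g(\psi^ty)\qquad\text{for all }t .$$

Write $y'-y=w^u+w^s$ with $w^u\in E^u(y)$ and $w^s\in E^s(y)$. Stokes' theorem, (2.7) and Lemma 2.11 give

$$|\tau|=\tfrac32|\omega(w^u,w^s)|+o(|y'-y|^2).$$

The spaces $E^u(y)$ and $E^s(y)$ are complementary Lagrangians, and $y$ is a density point. So we can choose $y'$ with $\tau$ nonzero and arbitrarily small. Then $g$ is constant along the orbit of $y$, and by ergodicity it is constant. The Pinsker $\sigma$-algebra is therefore trivial. This completes the proofs of Theorems 1 and 3. $\square$

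## APPENDIX

### Accumulation of Collisions

For falling balls the following statement is due to Simányi, see Proposition A.1 of [Sim(1996)]. We give a proof that covers both cases.

**Proposition A.1.** *An orbit that starts in the interior of $W$ and meets no corner during a bounded interval $[0,t_0)$ has only finitely many collisions in that interval.*

**Proof.** Assume that $t_0$ is the first accumulation point of collision times. We have

$$v(t)=v(0)-t\gamma+\sum_iA_i(t)e_i^*$$

with nondecreasing functions $A_i$. Since $v$ is bounded, so are the $A_i$. Hence $q(t)$ and $v(t)$ have limits as $t\uparrow t_0$.

Let $\mathcal J$ be the set of the facets that are hit infinitely often, and let $P$ be the orthogonal projection to the span of their normals. For $j\in\mathcal J$, the number $\langle e_j^*,q\rangle$ vanishes, and $\langle e_j^*,v\rangle$ changes sign, arbitrarily close to $t_0$. So $Pq\to0$ and $Pv\to0$. The partial energy

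$$\tfrac12|Pv|^2+\langle P\gamma,q\rangle$$

is constant near $t_0$, and hence it is zero there.

Its second term is nonnegative on $W$. For falling balls it equals $m_1q_1+\dots+m_kq_k$ for some $k\ge0$. In case (W), let $I$ be the complement of $\mathcal J$. Then $P\gamma=\gamma-\gamma_I$ is orthogonal to $e_i$ for $i\in I$, and $\langle P\gamma,e_j\rangle\ge\langle\gamma,e_j\rangle>0$ for $j\in\mathcal J$.

Thus $Pv=0$ near $t_0$. This contradicts the transversality of the collisions. $\square$

## References

[A-F-P(2000)] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford University Press, 2000.

[B-P(1994)] A. Berman, R. J. Plemmons, *Nonnegative Matrices in the Mathematical Sciences*, SIAM, 1994.

[Ch(1991)] N. I. Chernov, The ergodicity of a Hamiltonian system of two particles in an external field, *Physica D* **53** (1991), 233–239.

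[Ch(1993)] N. I. Chernov, Local ergodicity of hyperbolic systems with singularities, *Funct. Anal. Appl.* **27** (1993), 51–54.

[Ch-H(1996)] N. I. Chernov, C. Haskell, Nonuniformly hyperbolic K-systems are Bernoulli, *Ergodic Theory Dynam. Systems* **16** (1996), 19–44.

[H-T(2020)-I] M. Hofbauer-Tsiflakos, Certain systems of three falling balls satisfy the Chernov–Sinai Ansatz, arXiv:2009.05543.

[H-T(2020)-II] M. Hofbauer-Tsiflakos, A conditional proof of the non-contraction property for $N$ falling balls, arXiv:2009.05550.

[K-B(1994)] A. Katok (with K. Burns), Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems, *Ergodic Theory Dynam. Systems* **14** (1994), 757–785.

[K-S(1986)] A. Katok, J.-M. Strelcyn, *Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities*, Lecture Notes in Math. 1222, Springer, 1986.

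[K-S-Sz(1990)] A. Krámli, N. Simányi, D. Szász, A "transversal" fundamental theorem for semi-dispersing billiards, *Commun. Math. Phys.* **129** (1990), 535–560.

[L-W(1995)] C. Liverani, M. P. Wojtkowski, Ergodicity in Hamiltonian systems, *Dynamics Reported* **4** (1995), 130–202.

[O-W(1998)] D. Ornstein, B. Weiss, On the Bernoulli nature of systems with some hyperbolic structure, *Ergodic Theory Dynam. Systems* **18** (1998), 441–456.

[R-S(1961)] V. A. Rokhlin, Ya. G. Sinai, Construction and properties of invariant measurable partitions, *Dokl. Akad. Nauk SSSR* **141** (1961), 1038–1041.

[S-Ch(1987)] Ya. G. Sinai, N. I. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, *Russian Math. Surveys* **42**:3 (1987), 181–207.

[Sim(1996)] N. Simányi, The characteristic exponents of the falling ball model, *Commun. Math. Phys.* **182** (1996), 457–468.

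[Sim(2022)] N. Simányi, Conditional proof of the ergodic conjecture for falling ball systems, arXiv:2211.10874.

[Sim(2024)] N. Simányi, Proof of Wojtkowski's falling particle conjecture, arXiv:2407.12033.

[W(1985)] M. P. Wojtkowski, Invariant families of cones and Lyapunov exponents, *Ergodic Theory Dynam. Systems* **5** (1985), 145–161.

[W(1990)-I] M. P. Wojtkowski, A system of one dimensional balls with gravity, *Commun. Math. Phys.* **126** (1990), 507–533.

[W(1998)] M. P. Wojtkowski, Hamiltonian systems with linear potential and elastic constraints, *Fund. Math.* **157** (1998), 305–341.
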